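\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prethm}{Main theorem}
\newtheorem*{precor}{Corollary of main theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\D}{\mathrm D^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\rk}{rk}
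\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title{Calabi--Yau components of codimension one:\\ Semiorthogonal decompositions and forms of degree $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a smooth projective $n$-fold with a non-zero holomorphic $(n-1)$-form. We prove that if $\D(Y)$ has a semiorthogonal decomposition into two components of full support, then $Y$ is birationally a conic bundle and the decomposition restricts to Beilinson's on the general fibre. This applies to every Calabi--Yau component of dimension $n-1$. As a consequence we compute the geometric dimension of the Kuznetsov component of every cubic fourfold. For a very general cubic, this category does not embed in the derived category of any threefold.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Z$ be a smooth projective variety of dimension $n-1$ with trivial canonical bundle, and let $Y\to Z$ be a smooth $\PP^1$-fibration. By Bernardara \cite{Ber}, the derived category $\D(Y)$ has a semiorthogonal decomposition with components $\D(Z,\alpha)$ and $\D(Z)$, where $\alpha$ is the Brauer class of the fibration. Both components are Calabi--Yau of dimension $n-1$. On each fibre the decomposition is Beilinson's $\langle\cO(-1),\cO\rangle$.

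In general, Kuznetsov \cite[\S5]{KuzCY} showed that a Calabi--Yau component of the derived category of an $n$-fold has dimension $d\le n$. When $d=n$, the method of Kawatani--Okawa \cite{KO} shows that the component contains the structure sheaf of a general point, so it is close to being a variety. When $d=n-2$ this is far from true. The basic example is the Kuznetsov component
\[
\Ku(W)=\langle\cO_W,\cO_W(1),\cO_W(2)\rangle^\perp
\]
of a smooth cubic fourfold $W$. It is Calabi--Yau of dimension $2$, and for very general $W$ it is not the derived category of any twisted surface. Our purpose is to treat the remaining value $d=n-1$, and to show that generically nothing occurs beyond the conic bundles above.

The argument uses very little about Calabi--Yau categories. It gives a structure theorem for all decompositions of a variety carrying a form of degree $n-1$. We call a subcategory of $\D(Y)$ \emph{torsion} if each of its objects is supported on a proper closed subset. The following is a paraphrase of Theorem \ref{mainthm}.

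\begin{prethm}
Let $Y$ be a smooth projective variety of dimension $n\ge2$ with $H^0(Y,\Omega^{n-1}_Y)\ne0$, and let $\D(Y)=\langle\A,\B\rangle$ be a decomposition in which neither component is torsion. Then $Y$ has an almost holomorphic fibration in rational curves $C$ over a variety of positive geometric genus. For some integer $b$, we have $\cO_C(b-1)\in\A$ and $\cO_C(b)\in\B$ for the general fibre $C$.
\end{prethm}

In Corollary \ref{cy} we check that the hypotheses hold whenever $\A$ is Calabi--Yau of dimension $n-1$.

The main application concerns the \emph{geometric dimension} $\gdim\A$, the least dimension of a smooth projective variety whose derived category contains $\A$ as an admissible subcategory. Kuznetsov \cite{KuzRat} introduced this number in his approach to rationality, where the significant components of an $m$-fold are those of geometric dimension greater than $m-2$. For $\Ku(W)$ it lies between $2$ and $4$, and the difficulty is to decide when an embedding in a threefold exists. Theorem \ref{cubic} gives the complete answer.

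\begin{precor}
For a smooth cubic fourfold $W$, the category $\Ku(W)$ embeds in the derived category of a smooth projective threefold if and only if $\Ku(W)\simeq\D(S,\alpha)$ for a K3 surface $S$ and a Brauer class with $2\alpha=0$. It embeds in that of a surface if and only if one can take $\alpha=0$. In particular, $\gdim\Ku(W)=4$ for a very general cubic, and $\gdim\Ku(W)=3$ for a very general cubic containing a plane.
\end{precor}

\begin{rem}
The closest earlier result is that of Kawatani--Okawa \cite{KO} for forms of top degree: in any decomposition $\langle\A,\B\rangle$, one component is supported on the base locus of the canonical system. Lin \cite{Lin} extended it to paracanonical systems. Forms of degree $1$ are treated through the Albanese map by Pirozhkov \cite{Pir} and Okawa \cite{Oka}, and the case $n=2$ of the main theorem can be obtained by those methods. We use Kuznetsov's splitting of Hochschild homology along a decomposition \cite{KuzHH}, and Atiyah's relation between connections and degrees \cite{Ati}. The lattice conditions under which $\Ku(W)$ is a K3 surface, twisted or not, are due to Addington--Thomas \cite{AT}, Huybrechts \cite{Huy}, and Bayer--Lahoz--Macr\`i--Nuer--Perry--Stellari \cite{BLMNPS}. The question of embedding a Kuznetsov component in the derived category of a threefold appears in the problem list \cite{Report}.

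Our description of a general Calabi--Yau component is birational. We do not prove that every $2$-Calabi--Yau component of a threefold is equivalent to a twisted surface. For cubic fourfolds that last step comes from \cite{BLMNPS}.
\end{rem}

The proof has three steps.

First, a Hochschild homology class of degree $n-1$ is a natural transformation $\theta_E\colon E\to E\otimes\omega_Y[1]$. Its cone is, up to shift, an exact functor on coherent sheaves. Hence if $\theta$ vanishes on a complex, it vanishes on each cohomology sheaf. For a sheaf, vanishing means that there is a twisted connection along the foliation by curves defined by the $(n-1)$-form underlying $\theta$. A dimension count shows that, for any chosen form, the cohomology sheaves of all objects of $\A$ and of $\B$ carry such connections.

Next, we decompose the structure sheaf of a point $y$. This produces two sheaves with connection which differ only at $y$. A local computation shows that they have an associated curve through $y$, so the leaves of the foliation are algebraic.

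Finally, on a compact leaf a twisted connection fixes the slope of a bundle. We obtain one slope for $\A$ and a different one for $\B$. This forces the components of $\cO_y$ to split off summands supported on the leaf, and semiorthogonality of these summands shows that the leaf has genus zero.

The three steps are carried out in Sections \ref{sechoch}, \ref{secleaves} and \ref{secmain}. The statements used later are Proposition \ref{dichotomy} from the first of these, and Lemmas \ref{curve}, \ref{fibration} and \ref{slopes} from the second. Section \ref{secappl} contains the applications, including a reconstruction theorem and a criterion for indecomposability.

\medskip
\noindent{\bf Conventions}

Varieties are connected and defined over $\CC$. Throughout, $Y$ is smooth and projective of dimension $n\ge2$, with tangent bundle $T$ and canonical bundle $\omega$. Embeddings and equivalences of categories, and isomorphisms of functors, are taken in the dg sense, that is, at the level of Fourier--Mukai kernels. A kernel $K$ on $Y\times Y$ acts by $E\mapsto Rp_{2*}(K\otimes p_1^*E)$. In a decomposition $\langle\A,\B\rangle$ we have $\RHom(\B,\A)=0$. Hochschild homology is graded so that $H^q(\Omega^p_Y)$ contributes to $\HH_{p-q}(Y)$.

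\section{Hochschild classes and connections}\label{sechoch}

Here we translate the vanishing of a Hochschild class on an object into the existence of a connection, and we find classes that vanish on the components of a decomposition.

\subsection{Connections along a form}

Contraction identifies $T\otimes\omega$ with $\Omega^{n-1}_Y$. We shall view a holomorphic $(n-1)$-form as a section $\xi\in H^0(T\otimes\omega)$, that is, as a derivation $\xi\colon\cO_Y\to\omega$.

\begin{defi}
Let $\xi\in H^0(T\otimes\omega)$, and let $\lambda\in H^1(Y,\omega)$ be represented by a \v Cech cocycle $(\lambda_{ij})$ on an affine cover $(U_i)$. A {\bf $(\xi,\lambda)$-connection} on a coherent sheaf $F$ is a collection of $\CC$-linear maps of sheaves $\nabla_i\colon F|_{U_i}\to(F\otimes\omega)|_{U_i}$ such that
\[
\nabla_i(am)=a\nabla_i(m)+m\otimes\xi(a),\qquad \nabla_i(m)-\nabla_j(m)=m\otimes\lambda_{ij}.
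\]
\end{defi}

The existence of such a connection does not depend on the cover or on the cocycle.

\begin{lem}\label{basic}
Let $F$ have a $(\xi,\lambda)$-connection.
\begin{enumerate}
\item The following subsheaves, and the quotients by them, inherit $(\xi,\lambda)$-connections: the sections with support of dimension at most $1$; the sections supported in a given closed set; and $IF$, for an ideal sheaf $I$ with $\xi(I)\subset I\omega$.
\item For a line bundle $L$, the sheaf $F\otimes L$ has a $(\xi,\lambda')$-connection, where $\lambda'$ depends only on $\xi,\lambda,L$.
\item If $\xi=0$ and $\rk F>0$, then $\lambda=0$.
\item If $F=\cO_y$, then $\xi(y)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the $\nabla_i$ do not enlarge supports, and they preserve $IF$ by the Leibniz rule. For (2), trivialise $L$ on the $U_i$. The cocycle then changes by the logarithmic derivatives along $\xi$ of the transition functions. For (3), the $\nabla_i$ are $\cO_Y$-linear. Their generic traces are regular in codimension one, hence are sections $t_i$ of $\omega$, and $t_i-t_j=\rk(F)\lambda_{ij}$. For (4), apply the Leibniz rule to functions vanishing at $y$.
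\end{proof}

\subsection{Classes of degree $n-1$}

Set
\[
V=\Ext^1_{Y\times Y}(\Delta_*\cO_Y,\Delta_*\omega)=\HH_{n-1}(Y),\qquad g=h^0(\Omega_Y^{n-1}).
\]
A class $\theta\in V$ induces a map $\theta_E\colon E\to E\otimes\omega[1]$ for each $E\in\D(Y)$. The local-to-global spectral sequence gives an exact sequence
\begin{equation}\label{symbol}
0\to H^1(Y,\omega)\to V\xrightarrow{\ \xi\ }H^0(T\otimes\omega)\to0 .
\end{equation}
We call $\xi(\theta)$ the {\bf symbol} of $\theta$. The symbol map is surjective because the extension $0\to\Delta_*\Omega^1_Y\to\cO/I_\Delta^2\to\Delta_*\cO_Y\to0$ can be pushed out along any map $\Omega^1_Y\to\omega$. By Serre duality and Hodge symmetry $h^1(\omega)=g$, so $\dim V=2g$.

\begin{lem}\label{conn}
To each $\theta\in V$ there is associated a class $\lambda(\theta)\in H^1(Y,\omega)$, equal to $\theta$ when $\theta\in H^1(Y,\omega)$, with the following property. If $\theta_E=0$, then every cohomology sheaf $\cH^j(E)$ has a $(\xi(\theta),\lambda(\theta))$-connection.
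\end{lem}

\begin{proof}
Represent $\theta$ by an extension of sheaves $0\to\Delta_*\omega\to N\to\Delta_*\cO_Y\to0$. The sheaf $N$ is flat over the first factor and its support is finite over the second, so the functor $J$ with kernel $N$ is exact on coherent sheaves. There is a triangle
\[
E\otimes\omega\to J(E)\to E\xrightarrow{\theta_E}E\otimes\omega[1].
\]
If $\theta_E=0$, then $J(E)\to E$ has a section. Taking cohomology gives a section $s$ of $J(F)\to F$ for $F=\cH^j(E)$.

Regard $N$ as a sheaf of $\cO_Y$-bimodules, so that $J(F)=F\otimes_{\cO_Y}N$ with the right action. On $U_i$ choose $e_i\in N$ lifting $1$. Then $a\mapsto ae_i-e_ia\in\omega$ is the symbol $\xi$, and we define $\lambda(\theta)$ to be the class of $\lambda_{ij}=e_i-e_j$. These formulas fix the signs in \eqref{symbol}. Write $s(m)=m\otimes e_i-\nabla_i(m)$. Since $(m\otimes e_i)a=am\otimes e_i-m\otimes\xi(a)$, linearity of $s$ is the Leibniz rule for $\nabla_i$. Comparing the expressions on $U_i\cap U_j$ gives $\nabla_i-\nabla_j=\lambda_{ij}$.
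\end{proof}

\subsection{Splitting along a decomposition}

Fix a decomposition $\D(Y)=\langle\A,\B\rangle$. By \cite[Theorem 7.1]{KuzBC}, the projections $\pr_\B$ and $\pr_\A$ have kernels that fit into a triangle
\[
P_\B\xrightarrow{\ \varepsilon\ }\Delta_*\cO_Y\to P_\A .
\]
For a kernel $K$ we write $K^\omega=K\otimes p_1^*\omega$. Thus there is also a triangle $P_\B^\omega\to\Delta_*\omega\to P_\A^\omega$. Let $V_\A\subset V$ consist of the maps $\Delta_*\cO_Y\to\Delta_*\omega[1]$ that factor through $\Delta_*\cO_Y\to P_\A$, and let $V_\B\subset V$ consist of those that factor through $P_\B^\omega[1]\to\Delta_*\omega[1]$.

The next lemma is Kuznetsov's additivity theorem \cite{KuzHH} in the form we need. We use from \cite[\S4]{KuzHH} the identification $\HH_{n-1}(\A)=\Hom(P_\A,P_\A^\omega[1])$.

\begin{lem}\label{split}
We have $V=V_\A+V_\B$ and $V_\A\simeq\HH_{n-1}(\A)$. A class in $V_\A$ vanishes on every object of $\B$, and a class in $V_\B$ vanishes on every object of $\A\otimes\omega^{-1}$.
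\end{lem}

\begin{proof}
The last assertion holds because $\pr_\A(\B)=0$ and $\pr_\B(\A)=0$. For the others we show that
\begin{equation}\label{orth}
\RHom(P_\B,P_\A^\omega)=0,\qquad\RHom(P_\A,P_\B^\omega)=0 .
\end{equation}
By base change, it suffices to prove the first vanishing after restriction to every $\{y\}\times Y$, and the second after restriction to every $Y\times\{y\}$. The first becomes $\RHom(\pr_\B\cO_y,\pr_\A\cO_y)=0$. For the second, let $Q_\A,Q_\B$ be the restrictions of $P_\A,P_\B$ to $Y\times\{y\}$. The fibre of $\pr_\B E$ at $y$ is $\RHom(Q_\B^\vee,E)$. It vanishes for $E\in\A$, so $Q_\B^\vee\in\B$. In the same way $\RHom(Q_\A^\vee,\B)=0$. Hence $\RHom(Q_\B,Q_\A)=\RHom(Q_\A^\vee,Q_\B^\vee)=0$, and this complex is Serre dual to $\RHom(Q_\A,Q_\B\otimes\omega)$.

Now let $\theta\in V$. By \eqref{orth}, the map $\theta\varepsilon$ lifts to a map $P_\B\to P_\B^\omega[1]$, and the lift extends to $\Delta_*\cO_Y$. This gives $\theta'\in V_\B$ with $(\theta-\theta')\varepsilon=0$, so that $\theta-\theta'\in V_\A$. Also by \eqref{orth}, the composite
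\[
\Hom(P_\A,\Delta_*\omega[1])\to V\to\Hom(\Delta_*\cO_Y,P_\A^\omega[1])
\]
is an isomorphism, and both ends are isomorphic to $\Hom(P_\A,P_\A^\omega[1])$. The image of the first arrow is $V_\A$.
\end{proof}

\begin{prop}\label{dichotomy}
\begin{enumerate}
\item If $\A$ is torsion then $V_\A=0$, and if $\B$ is torsion then $V_\B=0$.
\item If $g>0$ and $\HH_{n-1}(\A)=0$, then $\A$ is torsion.
\item Suppose that neither component is torsion, and let $\xi\in H^0(T\otimes\omega)$. Then there are $\lambda_\A,\lambda_\B\in H^1(Y,\omega)$ such that all cohomology sheaves of objects of $\A$ have $(\xi,\lambda_\A)$-connections, and all those of objects of $\B$ have $(\xi,\lambda_\B)$-connections.
\end{enumerate}
\end{prop}

\begin{proof}
If $\B$ is not torsion, one of its objects has a cohomology sheaf of positive rank. Lemmas \ref{split}, \ref{conn} and \ref{basic}(3) then give the first of the following implications, and the second is proved in the same way:
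\begin{equation}\label{meet}
\B\text{ not torsion}\Rightarrow V_\A\cap H^1(\omega)=0,\qquad
\A\text{ not torsion}\Rightarrow V_\B\cap H^1(\omega)=0 .
\end{equation}

(1) Suppose $\A$ is torsion. Decomposing $\cO_Y$ shows that $\B$ is not. The category $\A$ is generated by the projection of a generator of $\D(Y)$, so all its objects are supported on one proper closed subset. For $y$ outside that subset, $\cO_y\in\B$. By Lemmas \ref{conn} and \ref{basic}(4), every class in $V_\A$ has zero symbol, and so $V_\A=0$ by \eqref{meet}. The case of $\B$ is symmetric.

(2) Here $V_\B=V$ contains $H^1(\omega)\ne0$, so \eqref{meet} applies.

(3) By \eqref{meet}, the symbol map is injective on $V_\A$ and on $V_\B$, so each has dimension at most $g$. Their sum has dimension $2g$. Hence each maps isomorphically onto $H^0(T\otimes\omega)$, and each contains a class with symbol $\xi$. Apply Lemmas \ref{split} and \ref{conn} to these two classes, and use Lemma \ref{basic}(2) to pass from $\A\otimes\omega^{-1}$ to $\A$.
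\end{proof}

\section{The leaves of the foliation}\label{secleaves}

Fix a non-zero $\xi\in H^0(T\otimes\omega)$, with corresponding form $\Omega\in H^0(\Omega_Y^{n-1})$. On the open set $Y^\circ=\{\xi\ne0\}$ it defines a regular foliation by curves. We study sheaves with connection first near a point, and then near a compact leaf.

\subsection{Formal structure}

Let $y\in Y^\circ$. After trivialising $\omega$, choose formal coordinates $x,z_1,\dots,z_{n-1}$ at $y$ with $\xi=\partial_x$. Put $R=\CC[[z]]$, so that $\widehat\cO_{Y,y}=R[[x]]$. We write $\widehat F$ for the completed stalk of a sheaf $F$.

\begin{lem}\label{formal}
If $F$ has a $(\xi,\lambda)$-connection, then $\widehat F\simeq F_0\otimes_RR[[x]]$ for a finitely generated $R$-module $F_0$.
\end{lem}

\begin{proof}
The connection extends to an $R$-linear operator $\nabla$ on $\widehat F$ with $[\nabla,x]=1$. The operator $\tau=\sum_k(-x)^k\nabla^k/k!$ converges $x$-adically. It kills $x\widehat F$, takes values in $F_0=\ker\nabla$, and is the identity modulo $x$. So $F_0\simeq\widehat F/x\widehat F$. Taylor's formula $m=\sum_kx^k\tau(\nabla^km)/k!$ gives the inverse of the natural map $F_0[[x]]\to\widehat F$.
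\end{proof}

In particular $x$ is a non-zero-divisor on $\widehat F$, so $\Hom(\cO_y,F)=0$.

\begin{lem}\label{curve}
Let $y\in Y^\circ$, and let $0\to F'\to F\to\cO_y\to0$ be an exact sequence in which $F'$ has a $(\xi,\lambda')$-connection and $F$ has a $(\xi,\lambda)$-connection. Let $F_1\subset F$ be the subsheaf of sections with support of dimension at most $1$. Then $F_1\to\cO_y$ is surjective, and near $y$ the support of $F_1$ is the leaf through $y$. In particular that leaf is algebraic.
\end{lem}

\begin{proof}
Take local cohomology of the completed sequence with respect to the ideal $(z)$:
\[
H^0_{(z)}(\widehat F)\to\CC\to H^1_{(z)}(\widehat F').
\]
By Lemma \ref{formal} and flat base change, the last term is $H^1_{(z)}(F_0')\otimes_RR[[x]]$. Multiplication by $x$ is injective on this module and zero on $\CC$. Hence the second arrow vanishes and the first is surjective.

All associated primes of $F/F_1$ have dimension at least $2$. The same holds after completion, since the completed local rings of an integral variety are reduced and equidimensional. Therefore $H^0_{(z)}(\widehat F)\subset\widehat F_1$, which proves the surjectivity.

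By Lemmas \ref{basic}(1) and \ref{formal}, $\widehat F_1=M\otimes_RR[[x]]$ for some finitely generated $M$. Since $\widehat F_1$ is non-zero of dimension at most $1$, the module $M$ is non-zero of finite length. So the support of $\widehat F_1$ is the formal leaf $z=0$.
\end{proof}

\subsection{Algebraic leaves}

\begin{lem}\label{fibration}
Suppose that every leaf in $Y^\circ$ is algebraic. Then there are a smooth projective variety $Z$ of dimension $n-1$ with $H^0(\omega_Z)\ne0$, dense open sets $U\subset Z$ and $Y_U\subset Y^\circ$, and a smooth proper morphism $f\colon Y_U\to U$ whose fibres are leaves.
\end{lem}

\begin{proof}
The family of closures of leaves \cite[Lemma 3.2]{AD} gives, after resolution, smooth projective varieties $Y'$ and $Z$, a birational morphism $\mu\colon Y'\to Y$, and a surjective morphism $f\colon Y'\to Z$ whose general fibre is irreducible and maps onto the closure of a leaf.

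Let $\eta_0\ne0$ be a rational top form on $Z$. Both $\mu^*\Omega$ and $f^*\eta_0$ are annihilated by contraction with the foliation, so $\mu^*\Omega=\varphi f^*\eta_0$ for a rational function $\varphi$. Holomorphic forms on $Y$ are closed, so $d\varphi\wedge f^*\eta_0=0$ and $\varphi$ is constant on the general fibre. Thus $\mu^*\Omega=f^*\eta$ for a rational top form $\eta\ne0$. It is holomorphic, as one sees by restricting to a general very ample divisor of $Y'$ and taking the trace down to $Z$.

An exceptional divisor of $\mu$ has image of dimension at most $n-2$, so $\mu^*\Omega$ pulls back to zero on it. On the other hand, $f^*\eta$ pulls back to a non-zero form on any divisor dominating $Z$. Hence the exceptional locus of $\mu$, which is a union of divisors, does not dominate $Z$. Let $U$ be the complement in $Z$ of its image, of the critical values of $f$, and of the zeros of $\eta$. Then $Y_U=f^{-1}(U)$ has the stated properties.
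\end{proof}

\subsection{Slopes on a compact leaf}

In the situation of Lemma \ref{fibration}, the derivation $\xi$ induces an isomorphism $\Omega^1_{Y_U/U}\simeq\omega|_{Y_U}$. A class $\lambda\in H^1(Y,\omega)$ therefore gives a section of $R^1f_*\Omega^1_{Y_U/U}\simeq\cO_U$, that is, a regular function $c(\lambda)$ on $U$. We normalise the last isomorphism so that, for a line bundle on a fibre with local connections $\nabla_i$, the cocycle $\nabla_i-\nabla_j$ is sent to the degree.

Fix a fibre $C$, of genus $\gamma$ and with ideal sheaf $I$. We use the same symbol $c(\lambda)$ for the value at the corresponding point of $U$.

\begin{lem}\label{slopes}
Let $F$ be a coherent sheaf on $Y$ with a $(\xi,\lambda)$-connection.
\begin{enumerate}
\item Each $I^kF/I^{k+1}F$ is either zero or a vector bundle on $C$ of slope $c(\lambda)$.
\item If $F$ is supported on $C$ and has length $m$ at the generic point, then $\chi(F)=m(c(\lambda)+1-\gamma)$.
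\item If $F$ also has a $(\xi,\lambda')$-connection with $c(\lambda')\ne c(\lambda)$, then the support of $F$ is disjoint from $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $C$ is a leaf, $\xi(I)\subset I\omega$. By Lemma \ref{basic}(1), the sheaf $G=I^kF/I^{k+1}F$ has a $(\xi,\lambda)$-connection. Under $\Omega^1_C\simeq\omega|_C$ the $\nabla_i$ are ordinary connections on $C$, so $G$ is locally free. The induced connections on $\det G$ differ by $\rk(G)\lambda_{ij}$, whence $\deg G=\rk(G)c(\lambda)$. This proves (1), and (2) follows by Riemann--Roch. In case (3), part (1) gives $F/IF=0$, and we conclude by Nakayama's lemma.
\end{proof}

\section{Decompositions with two components of full support}\label{secmain}

We now apply the preceding lemmas to the components of the structure sheaf of a point.

\begin{thm}\label{mainthm}
Let $Y$ be smooth and projective of dimension $n\ge2$ with $H^0(\Omega^{n-1}_Y)\ne0$. Let $\D(Y)=\langle\A,\B\rangle$, with neither $\A$ nor $\B$ torsion.
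\begin{enumerate}
\item There are a smooth projective $(n-1)$-fold $Z$ with $H^0(\omega_Z)\ne0$, dense open sets $U\subset Z$ and $Y_U\subset Y$, and a smooth proper morphism $f\colon Y_U\to U$ all of whose fibres are isomorphic to $\PP^1$.
\item There is an integer $b$ such that $\cO_C(b-1)\in\A$ and $\cO_C(b)\in\B$ for every fibre $C$ of $f$.
\end{enumerate}
\end{thm}

Since $Z$ is not uniruled, $f$ is the maximal rationally connected fibration of $Y$.

\begin{proof}
Fix $\xi\ne0$, and let $\lambda_\A,\lambda_\B$ be given by Proposition \ref{dichotomy}(3). For $y\in Y^\circ$, consider the triangle $B\to\cO_y\to A$ with $B\in\B$ and $A\in\A$. The induced map $\cO_y\to\cH^0(A)$ is zero by Lemma \ref{formal}. Writing $F=\cH^0(B)$ and $F'=\cH^{-1}(A)$, we see that the long exact sequence of cohomology breaks up as
\begin{equation}\label{les}
0\to F'\to F\to\cO_y\to0,\qquad\cH^{j-1}(A)\simeq\cH^j(B)\quad(j\ne0).
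\end{equation}
By Lemma \ref{curve} the leaf through $y$ is algebraic. As $y\in Y^\circ$ was arbitrary, Lemma \ref{fibration} provides $f\colon Y_U\to U$.

Let $C$ be a fibre of $f$, of genus $\gamma$, and take $y\in C$. Put $c_\A=c(\lambda_\A)$ and $c_\B=c(\lambda_\B)$. Let $G\subset F$ and $G'\subset F'$ be the subsheaves of sections supported on $C$. By Lemma \ref{curve}, $G$ agrees with $F_1$ near $y$ and maps onto $\cO_y$. So we have an exact sequence and an isomorphism
\[
0\to G'\to G\to\cO_y\to0,\qquad F'/G'\simeq F/G .
\]
The sheaves $G$ and $G'$ have the same length $m\ge1$ at the generic point of $C$. By Lemmas \ref{basic}(1) and \ref{slopes}(2),
\begin{equation}\label{difference}
1=\chi(G)-\chi(G')=m(c_\B-c_\A).
\end{equation}

In particular $c_\A\ne c_\B$. Now $F/G\simeq F'/G'$ has both a $(\xi,\lambda_\B)$-connection and a $(\xi,\lambda_\A)$-connection, and by \eqref{les} so does $\cH^j(B)$ for $j\ne0$. By Lemma \ref{slopes}(3), the supports of all these sheaves are disjoint from $C$. Thus $C$ is a connected component of the supports of $B$ and of $A$, and the corresponding direct summands are $G$ and $G'[1]$. Semiorthogonal components are closed under summands, so $G\in\B$ and $G'\in\A$.

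It follows that $\RHom(G,G')=0$. The complex $Rf_*R\mathcal Hom(G,G')$ on $U$ is supported at one point and has no hypercohomology, so it is zero. If $i\colon C\to Y$ is the inclusion, base change along the flat morphism $f$ gives
\[
\RHom_C(Li^*G,Li^*G')=0 .
\]
A complex on a smooth curve is the sum of its shifted cohomology sheaves, so $\RHom_C(G/IG,G'/IG')=0$. By Lemma \ref{slopes}(1), $G/IG$ and $G'/IG'$ are non-zero vector bundles of slopes $c_\B$ and $c_\A$. Riemann--Roch gives $c_\B-c_\A=1-\gamma$, and \eqref{difference} becomes
\[
m(1-\gamma)=1 .
\]
Hence $\gamma=0$ and $m=1$. By Lemma \ref{slopes}(1), $G$ is then a line bundle on $C\simeq\PP^1$ of degree $c_\B$, and $G'=G(-y)$.

Finally, the regular function $c(\lambda_\B)$ on $U$ takes only integer values, so it is a constant $b$.
\end{proof}

\section{Applications and examples}\label{secappl}

Every admissible subcategory $\A\subset\D(Y)$ is part of a decomposition $\langle\A,\B\rangle$ with $\B={}^\perp\A$. Its Serre functor is $S_\A(E)=\pi(E\otimes\omega[n])$, where $\pi$ is right adjoint to the inclusion. If $\B$ is torsion, then for general $y$ we have
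\begin{equation}\label{point}
\cO_y\in\A\quad\text{and}\quad S_\A(\cO_y)\simeq\cO_y[n].
\end{equation}
This observation and Proposition \ref{dichotomy}(1) let us verify the hypotheses of Theorem \ref{mainthm} from intrinsic properties of $\A$.

\subsection{Calabi--Yau components}

We say that $\A$ is Calabi--Yau of dimension $d$ if $S_\A\simeq[d]$. In that case $\HH_d(\A)\simeq\HH^0(\A)$, which is non-zero unless $\A=0$ \cite[\S5]{KuzCY}.

\begin{cor}\label{cy}
Let $\A\subset\D(Y)$ be a non-zero admissible subcategory which is Calabi--Yau of dimension $n-1$. Then the conclusions of Theorem \ref{mainthm} hold. In particular, there are objects $E,F\in\A$ with
\[
\chi(F,F)=0,\qquad\chi(E,F)=2 .
\]
If $Y$ has a line bundle of degree $1$ on the fibres of $f$, we can instead arrange $\chi(E,F)=1$.
\end{cor}

\begin{proof}
By Lemma \ref{split}, $V_\A\ne0$. So $g>0$, and $\A$ is not torsion by Proposition \ref{dichotomy}(1). By \eqref{point}, $\B$ is not torsion either. Thus the theorem applies.

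Take $F=\cO_C(b-1)$. The normal bundle of $C$ is trivial of rank $n-1\ge1$, so $\chi(F,F)=0$. For $G\in\D(Y)$ we have $\chi(\pr_\A G,F)=\chi(G,F)$. Hence, for a line bundle $L$, the object $E=\pr_\A(L^{-1}\oplus\cO_Y[1])$ satisfies $\chi(E,F)=\deg L|_C$. The choice $L=\omega^{-1}$ gives the value $2$.
\end{proof}

\subsection{Cubic and Gushel--Mukai fourfolds}

Let $W$ be a smooth cubic fourfold. The category $\Ku(W)$ is Calabi--Yau of dimension $2$ \cite{KuzCY}. Let $N(W)$ be the lattice of Hodge classes in its Mukai lattice \cite{AT}. Each object $E$ has a class $v(E)\in N(W)$, and $(v(E),v(F))=-\chi(E,F)$. We need the following result.

\begin{thm}[{\cite[Proposition 33.1 and its proof]{BLMNPS}}]\label{moduli}
Let $v\in N(W)$ be a non-zero primitive class with $(v,v)=0$. Then there are a projective K3 surface $S$, a class $\alpha\in\Br(S)$, and an equivalence $\D(S,\alpha)\simeq\Ku(W)$ taking the structure sheaves of points to objects of class $v$.
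\end{thm}

\begin{thm}\label{cubic}
Let $W$ be a smooth cubic fourfold. Then:
\begin{enumerate}
\item $\gdim\Ku(W)=2$ if and only if $\Ku(W)\simeq\D(S)$ for a K3 surface $S$;
\item $\gdim\Ku(W)\le3$ if and only if $\Ku(W)\simeq\D(S,\alpha)$ for a K3 surface $S$ and a class $\alpha$ with $2\alpha=0$;
\item in all other cases $\gdim\Ku(W)=4$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $2\le\gdim\Ku(W)\le4$, since $\HH_2(\Ku(W))\ne0$ and $\dim W=4$.

Suppose that $\Ku(W)$ embeds in $\D(Y)$ for a threefold $Y$, and let $E,F$ be as in Corollary \ref{cy}. Write $v(F)=kv$ with $v$ primitive and $k>0$. Then $(v,v)=0$, and $r=-(v(E),v)$ divides $2$. Under the equivalence of Theorem \ref{moduli}, $E$ corresponds to an $\alpha$-twisted complex of rank $r$. Its determinant is an $r\alpha$-twisted line bundle, so $r\alpha=0$.

Suppose next that $\Ku(W)$ embeds in $\D(X)$ for a surface $X$. By pullback it embeds in $\D(X\times\PP^1)$. The base of the fibration in Theorem \ref{mainthm} is not uniruled, so that fibration contracts the general curve $\{x\}\times\PP^1$, and these curves are its fibres. Since $\cO_{\PP^1}(1)$ has degree $1$ on them, the argument above gives $r=1$ and $\alpha=0$.

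The converse in (1) is clear. For the converse in (2), suppose $2\alpha=0$. By de Jong's period-index theorem \cite{dJ}, $\alpha$ is represented over the function field of $S$ by a central simple algebra of degree $2$. On a smooth surface this extends to an Azumaya algebra \cite{AG}. The associated $\PP^1$-fibration is a smooth projective threefold, and its derived category contains $\D(S,\alpha)$ \cite{Ber}.
\end{proof}

\begin{ex}
For a very general cubic, $N(W)=A_2$ is positive definite \cite{AT}. It has no isotropic class, so $\gdim\Ku(W)=4$. This case uses only Corollary \ref{cy}, and not Theorem \ref{moduli}.

Let $W$ be very general in the Hassett divisor $\mathcal C_d$. Then $N(W)$ has rank $3$ and discriminant $d$. If $4$ or $9$ divides $d$, it contains no hyperbolic plane \cite{AT}, and so $\Ku(W)$ is not an untwisted K3 surface.

For $d=8$, the cubic contains a plane and $\Ku(W)\simeq\D(S,\alpha)$ with $2\alpha=0$ \cite{KuzCubic}. Hence $\gdim\Ku(W)=3$.

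For $d=18$, the lattice has an isotropic class \cite{Huy}, so $\Ku(W)$ is again a twisted K3 surface. However, if a primitive isotropic class $v$ has divisibility $r$, then adjoining $v/r$ gives an integral overlattice of index $r$, so $r^2$ divides $18$. The value $r=1$ would give a hyperbolic plane. Hence $r=3$, which is incompatible with Corollary \ref{cy}, and $\gdim\Ku(W)=4$.
\end{ex}

\begin{ex}
The Kuznetsov component of a Gushel--Mukai fourfold is Calabi--Yau of dimension $2$. For a very general such fourfold, the Euler form on its numerical Grothendieck group is definite \cite{KP}. By Corollary \ref{cy}, this category also has geometric dimension $4$.
\end{ex}

\subsection{Reconstruction and indecomposability}

The main theorem extends the reconstruction theorem of Bondal--Orlov \cite{BO}, in birational form, to embeddings of codimension one.

\begin{cor}\label{torelli}
Let $X$ be a smooth projective $(n-1)$-fold with $\omega_X$ ample and $H^0(\omega_X)\ne0$. If there is an embedding $\Phi\colon\D(X)\to\D(Y)$, then $Y$ is birational to a conic bundle over $X$.
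\end{cor}

\begin{proof}
Let $\A$ be the image of $\Phi$. Since $\HH_{n-1}(\A)=H^0(\omega_X)\ne0$, we have $g>0$ and $\A$ is not torsion. The Serre functor of $X$ shifts cohomology sheaves by $n-1$, so $\B$ is not torsion by \eqref{point}. Apply Theorem \ref{mainthm}, and put $F_z=\cO_C(b-1)$ for $C=f^{-1}(z)$.

The sheaf $\cO_C(b-2)$ lies in $\B\otimes\omega=\A^\perp$. Applying $\pi$ to the Euler sequence
\[
0\to F_z\otimes\omega\to\cO_C(b-2)^{\oplus2}\to F_z\to0
\]
therefore gives $S_\A(F_z)\simeq F_z[n-1]$. So $F_z$ is a point object. By \cite[Proposition 2.2]{BO}, it is a shift of $\Phi(\cO_{x(z)})$ for a point $x(z)\in X$, and the map $z\mapsto x(z)$ is injective.

For $y\in Y_U$ we have $\pr_\A\cO_y=F_{f(y)}[1]$. Thus $y$ lies in the support of $\Phi(\cO_x)$ exactly when $x=x(f(y))$. It follows that the graph of $y\mapsto x(f(y))$ is the support of the kernel of $\Phi$ over $Y_U$, and so is algebraic. The map $z\mapsto x(z)$ is therefore birational from $Z$ to $X$.
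\end{proof}

Proposition \ref{dichotomy} also has consequences for arbitrary components.

\begin{cor}
\begin{enumerate}
\item If $H^0(\Omega_Y^{n-1})\ne0$, then every exceptional object and every phantom subcategory of $\D(Y)$ is supported on a proper closed subset.
\item If $\Omega_Y^{n-1}$ is globally generated, then $\D(Y)$ has no non-trivial semiorthogonal decomposition.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the subcategories concerned have $\HH_{n-1}=0$, so Proposition \ref{dichotomy}(2) applies.

For (2), the bundle $\det\Omega_Y^{n-1}=\omega^{\otimes(n-1)}$ is nef, so $Y$ is not uniruled. By Theorem \ref{mainthm}, one component of any decomposition $\langle\A,\B\rangle$ is torsion. Suppose it is $\B$; the other case is the same. Then $V_\A=V$, so a cohomology sheaf $F$ of an object of $\B$ has a connection along every $\xi$. By Lemma \ref{formal}, each $\xi$ is tangent to the support of $F$ at its smooth points. These sections generate $T\otimes\omega$ and the support is a proper subset of $Y$, so it is empty. Hence $\B=0$.
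\end{proof}

\end{document}
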